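\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn*}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}

\begin{document}

\title[Sharp thresholds and order of contact]{Generalizations of the Schr\"odinger maximal operator:\\ sharp thresholds and order of contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_t^Pf$ solve the linear dispersive equation with real polynomial symbol $P$ and initial value $f\in H^s(\R^n)$. Carleson's problem asks for the threshold in $s$ above which $T_t^Pf\to f$ almost everywhere. For symbols of higher degree there are many counterexamples, but none had been matched by a positive result below $s=1/2$. We determine the threshold for a large class of symbols in every dimension $n\ge3$. It equals $1/2-1/(2j)$, where $j$ is the highest order of contact between the graph of the leading form and a non-horizontal line, provided that $j$ is large in terms of $n$ and the form is suitably nondegenerate. This covers generic members of families whose codimension does not grow with the degree. For forms that are generic without restriction, we obtain bounds independent of the degree. The main tool is a multilinear restriction estimate for hypersurfaces whose transversality fails to finite order.
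\end{abstract}

\maketitle

\section{Introduction}

Let $P\in\R[X_1,\ldots,X_n]$ have degree $k\ge2$ and leading form $P_k$. The function
\[
T_t^Pf(x)=\frac1{(2\pi)^n}\int_{\R^n}\hat f(\xi)e^{i(\xi\cdot x+P(\xi)t)}\,d\xi
\]
solves $\partial_tu=iP(D)u$ with $u(\cdot,0)=f$. Write $s_c(P)$ for the infimum of those $s$ for which
\begin{equation}\label{max}
\Big\|\sup_{0<t<1}|T_t^Pf|\Big\|_{L^1(B(0,1))}\le C_s\|f\|_{H^s(\R^n)}.
\end{equation}
By standard arguments \cite[Appendix A]{Pie20}, $T_t^Pf\to f$ a.e.\ as $t\to0$ for all $f\in H^s$ if $s>s_c(P)$, and this fails if $s<s_c(P)$.

The problem of finding $s_c(|\xi|^2)$ was posed by Carleson \cite{Car80}. The answer is $n/(2(n+1))$, by \cite{Car80,DK82} in one dimension and \cite{Bou16,DGL17,DZ19} in higher dimensions; convergence at the endpoint has been announced in \cite{OAI26}. For nondegenerate indefinite quadratic forms the answer is $1/2$ \cite{RVV06}. In higher degree one has $1/4\le s_c(P)\le1/2$ whenever $\nabla P_k$ vanishes only at the origin \cite{Sjo98,BD91,RVV06}. Chu and Pierce \cite{CP23} raised the lower bound for forms of small intertwining rank, and asked what the threshold is when $P_k$ belongs to a generic class.

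An exact answer needs a positive result as well as a counterexample. We prove positive results governed by the following invariant. Throughout, $D_v=v\cdot\nabla$.

\begin{dfn*}[Contact order]
For nonzero $\xi,v\in\R^n$, the \emph{contact order} of $(\xi,v)$ is the least $l\ge2$ with $D_v^lP_k(\xi)\ne0$, or $\infty$ if there is none. The pair is \emph{horizontal} if $D_vP_k(\xi)=0$. Let $j(P)$ be the largest contact order of a non-horizontal pair. We call $v$ \emph{special at $\xi$} if $v\notin\R\xi$ and $(\xi,v)$ has contact order greater than $2n$.
\end{dfn*}

\begin{dfn*}[Tame form]
A form $P_k$ of degree $k\ge2n$ is \emph{tame} if:
\begin{enumerate}[(T1)]
\item $\nabla P_k(\xi)\neq0$ for all $\xi\in\R^n\setminus\{0\}$;
\item there are no linearly independent $\xi,v$ with $D_v^lP_k(\xi)=0$ for all $0\le l\le 2n-2$;
\item at each $\xi\neq 0$ there is, up to scalars, at most one special $v$, and for this $v$ the vectors $\nabla D_v^lP_k(\xi)$, $0\le l\le n-1$, are a basis of $\R^n$.
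\end{enumerate}
\end{dfn*}

Our main result is:

\begin{thm}\label{thm:main}
Fix $n\ge3$ and set $j_0=9n^2\big(24(n+1)^4\big)^{3n^2+3n+1}$. If $P\in\R[X_1,\ldots,X_n]$ has a tame leading form, then
\[
\frac12-\frac1{2j(P)}\le s_c(P)\le\frac12-\frac1{2\max\{j(P),j_0\}}.
\]
In particular, $s_c(P)=\frac12-\frac1{2j(P)}$ whenever $j(P)\ge j_0$.
\end{thm}

The size of $j_0$ is not optimized. What matters is that it does not depend on the degree or the coefficients of $P$.

\subsection{Relation to previous literature}
Counterexamples beyond $1/4$ for higher-degree symbols were built from exponential sums in \cite{ACP23,EPV22,CP23}. More recently Chu \cite{Chu26}, adapting an idea of \cite{RVV06}, proved $s_c\ge\frac12-\frac1{2j}$ for leading forms of certain shapes, and $s_c\ge1/3$ for generic binary forms of odd degree. The lower bound in Theorem \ref{thm:main} is her construction, stated without coordinates. Her results were known to be sharp only when they reach $1/2$.

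The new content of Theorem \ref{thm:main} is the upper bound. The method of Du and Zhang \cite{DZ19} extends to symbols with definite Hessian \cite{CK18}, but it relies on $\ell^2$ decoupling, which fails in that form for indefinite Hessians. To our knowledge, the only thresholds previously known for $n\geq 3$ and symbols satisfying (T1) were $n/(2(n+1))$ and $1/2$.

\subsection{Genericity}
A property is \emph{generic} in a linear space of real forms if it holds outside a proper algebraic subset. Let $\Lcal_{j,k}$ be the space of forms of degree $k$ that omit the monomials $X_1^{k-l}X_2^l$ for $2\le l<j$. Up to a linear change of variables, these are the forms with a linearly independent pair of contact order at least $j$.

\begin{thm}\label{thm:strata}
Let $n\ge3$, $j\ge j_0$ and $k\ge j+2n$. For generic $P_k\in\Lcal_{j,k}$, every $P$ with leading form $P_k$ has $s_c(P)=\frac12-\frac1{2j}$.
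\end{thm}

Thus infinitely many thresholds occur in each dimension. The $\mathrm{GL}_n(\R)$-orbits of the forms in Theorem \ref{thm:strata} fill a set of codimension $j-2n$ among all forms of degree $k$, however large $k$ is. By comparison, the class treated in \cite{CP23} has codimension of order $k^{n-1}$. For forms that are generic without restriction, we prove the following.

\begin{thm}\label{thm:generic}
Let $n\ge3$, and let $P$ have a generic leading form of degree $k\ge 3$.
\begin{enumerate}[(i)]
\item If $k\ge2n$, then $s_c(P)\le\frac12-\frac1{2j_0}$.
\item If $k$ is odd, then $s_c(P)\ge\frac12-\frac1{4n-2}$.
\item If $k$ is odd and $k\le2n-3$, then $s_c(P)=\frac12$.
\end{enumerate}
\end{thm}

The bound in (ii) is strictly larger than the Schr\"odinger threshold.

\subsection{Further directions}
We do not determine $s_c(P)$ for generic forms outside the range in (iii), and we do not treat endpoints. For generic forms of odd degree $k>2n$ we show that $j(P)\in\{2n-1,2n\}$. It is natural to guess that $s_c(P)=\frac12-\frac1{2j(P)}$ for these forms too, but the exponent in our multilinear estimate is far too small to prove it.

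\subsection{Notation}
Put $d=n+1$. We write $X=(x,t)$ for points of space-time and $(\xi,\tau)$ for frequencies, and set
\[
p(\xi,\tau)=\tau-P_k(\xi).
\]
A function $F\in L^2(\R^d)$ has \emph{spectrum in} $Z$ if $\hat F=0$ a.e.\ outside $Z$. Our sets $Z$ are bounded, so $F$ is continuous. Given a measure $\nu$ and a finite tuple $\mathbf F=(F_i)$, define
\[
\Ical(\mathbf F)=\int\min_i|F_i|^2\,d\nu,\qquad \Ecal(\mathbf F)=\sum_i\|F_i\|_2^2.
\]
Constants implied by $\ll$ and $O(\cdot)$ may depend on $n$, $P$ and a small parameter $\ep$. Exponents denoted by $C$ depend only on $n$ and $k$.

\section{Method of proof}

We will deduce Theorem \ref{thm:main} from two statements.

\begin{thm}\label{thm:est}
Let $n\geq 3$, let $P_k$ be tame, and put $\ga=1/\max\{j(P),j_0\}$. If $0<\del\le1$ and $F$ has spectrum in $\{1/2\le|\xi|\le2,\ |p|\le\del\}$, then for every $\ep>0$,
\begin{equation}\label{est}
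\int_{\R^n}\sup_{t\in\R}|F(x,t)|^2\,dx\ll\del^{\ga-\ep}\|F\|_2^2.
\end{equation}
\end{thm}

\begin{prop}\label{prop:lower}
Every real polynomial $P$ of degree $k\ge2$ satisfies $s_c(P)\ge\frac12-\frac1{2j(P)}$.
\end{prop}

If the spectrum of $F$ lies in $\{\tau\in I\}$ for an interval $I$, then Bernstein's inequality in $t$ gives
\begin{equation}\label{trivial}
\int_{\R^n}\sup_t|F(x,t)|^2\,dx\ll|I|\,\|F\|_2^2.
\end{equation}
This proves Theorem \ref{thm:est} when $j(P)=\infty$. In \S\S\ref{sec:tame}--\ref{sec:line} we therefore assume that $j=j(P)$ is finite.

\subsection{Heuristic overview}
A line of contact order $j$ stays inside $\{|p|\le\del\}$ for a length $\del^{1/j}$, and a function with spectrum along this segment saturates \eqref{trivial}. We must show that a longer range of $\tau$ gives nothing more.

Step 1: Subdivide the range of $\tau$. Either we reach length $\del^{\ga}$ and use \eqref{trivial}, or we reach $k+1$ separated pieces inside an interval of some length $\rho>\del^\ga$.

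Step 2: Prove that several pieces gain a factor $\del^c$ unless they share a direction of high contact. Here $c$ is tiny, but it depends only on $n$. This confines the pieces to a neighborhood of one line.

Step 3: Shrink that neighborhood, tilting the line as necessary, until the pieces become transverse after an affine rescaling. If $p$ has size $\mu$ on the final neighborhood, Step 2 gives the bound $\rho(\del/\mu)^c$. No line is flatter than order $j$, so $\mu\gg\rho^j$. When $c\ge1/j$, this yields
\[
\rho(\del/\mu)^c\le\rho(\del/\mu)^{1/j}\ll\del^{1/j}.
\]
Thus a crude gain in Step 2 leads to a sharp result, as long as Steps 1 and 3 lose nothing.

The alternative between one dominant piece and several transverse pieces is due to Bourgain and Guth \cite{BG11}. Multilinear restriction was brought to Carleson's problem by Bourgain \cite{Bou13}, and the passage to a measure with $n$-dimensional growth follows \cite{DZ19}. Multilinear estimates in which curvature compensates for missing transversality appear in \cite{Bej20,BC26}.

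\subsection{Outline of the paper}
In \S\ref{sec:tame} we describe the directions of high contact of a tame form. In \S\ref{sec:multi} we prove the multilinear estimate. Sections \ref{sec:reduce} and \ref{sec:line} prove Theorem \ref{thm:est}, and \S\ref{sec:end} completes the proof of Theorem \ref{thm:main}. The statements on genericity are proved in \S\ref{sec:generic}.

\section{Properties of tame forms}\label{sec:tame}

Let $P_k$ be tame. A special pair $(\xi,v)$ is never horizontal: otherwise $v$ would be orthogonal to each vector of the basis in (T3). Its contact order is therefore at most $j$.

The rays on which $P_k$ vanishes are horizontal lines in the graph. Our first lemma controls directions close to a ray.

\begin{lemma}\label{lem:radial}
There is $\alpha>0$ such that if $1/4\le|\xi|\le4$ and the unit vector $v$ makes an angle at most $\alpha$ with $\R\xi$, then $|P_k(\xi)|\ll\max_{2\le l\le2n}|D_v^lP_k(\xi)|$.
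\end{lemma}

The main result of this section labels frequencies so that two points with a common direction of high contact have almost the same label. Let $U\subset\R^n$ be a ball, let $I$ be an interval of length $\rho$ with center $\tau_*$, and set
\[
Z=\{(\xi,\tau):\xi\in U,\ \tau\in I,\ |p(\xi,\tau)|\le\rho^{2n+1}\}.
\]
Call $a,a'\in Z$ \emph{linked} if their $\tau$-coordinates differ by at least $\rho^2$ and some unit vector $w\in\R^d$ satisfies
\[
|D_w^lp(a)|<\rho^{2n+1},\qquad|D_w^lp(a')|<\rho^{2n+1}\qquad(1\le l\le3n).
\]

\begin{prop}\label{prop:link}
Every $\xi_0$ with $1/2\le|\xi_0|\le2$ is the center of a ball $U$ with the following property. For all sufficiently small $\rho$ and all $I$, there is a continuous map $\Lambda:Z\to\R^n$ with $|\Lambda|\ll1$ such that, whenever $a,a'$ are linked,
\begin{equation}\label{samelabel}
|\Lambda(a)-\Lambda(a')|\ll\rho^{2n+1},
\end{equation}
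and there are $\xi_*,v\in\R^n$ of size $O(1)$ for which:
\begin{enumerate}[(i)]
\item $|p(\xi_*+(\tau-\tau_*)v,\tau)|\ll\rho^{2n+1}$ for $\tau\in I$;
\item $|\xi-\xi_*-(\tau-\tau_*)v|\ll|\Lambda(\xi,\tau)-\Lambda(a)|+\rho^{2n+1}$ for all $(\xi,\tau)\in Z$;
\item the vectors $\nabla D_v^lP_k(\xi_*)$, $0\le l<n$, have determinant $\gg1$ in absolute value;
\item $\max_{2\le l\le j}|D_{v'}^lP_k(\xi')|\gg1$ whenever $|\xi'-\xi_*|+|v'-v|\le\rho$.
\end{enumerate}
\end{prop}

\subsection{Proof of Lemma \ref{lem:radial}}
After multiplying $v$ by a scalar of size comparable to $1$, write $v=\xi+\sigma e$, where $e$ is a unit vector orthogonal to $\xi$ and $\sigma\ge0$ is small. Expand
\[
P_k(\xi+uv)=\sum_lh_lu^l,\qquad P_k(\xi+ye)=\sum_ig_iy^i,
\]
and put $\kappa=\max_{2\le l\le2n}|h_l|$. By homogeneity,
\[
\sum_ig_i\sigma^iy^i=P_k((1-y)\xi+yv)=\sum_lh_ly^l(1-y)^{k-l}.
\]
Comparing coefficients,
\[
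g_i\sigma^i=(-1)^i\binom ki\Big(h_0-\frac ikh_1\Big)+O(\kappa)\qquad(0\le i\le2n).
\]
Since $k\ge2n$, the cases $i=2n-1,2n$ give $|h_0|+|h_1|\ll\kappa+\sigma^{2n-1}$. Hence $|g_i|\sigma^i\ll\kappa+\sigma^{2n-1}$ for all $i\le2n-2$. By (T2) and compactness, one of these $|g_i|$ is $\gg1$. So $\sigma^{2n-2}\ll\kappa$ once $\sigma$ is small enough, and then $|P_k(\xi)|=|h_0|\ll\kappa$. \qed

\subsection{Proof of Proposition \ref{prop:link}}
Suppose $a,a'$ are linked through $w=(v,b)$. We have $D_wp=b-D_vP_k$ and $D_w^lp=-D_v^lP_k$ for $l\ge2$. In particular $|v|\gg1$. At one of the two points $|\tau|\ge\rho^2/2$, so that $|P_k(\xi)|\gg\rho^2$. By Lemma \ref{lem:radial}, $v$ makes an angle greater than $\alpha$ with $\R\xi$ there. By compactness, $v/|v|$ is as close as we please to a special direction at $\xi_0$, provided that $U$ and $\rho$ are small. If $\xi_0$ has no special direction, there are no linked points and we take $\Lambda=0$.

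Otherwise let $v_0$ be the special vector at $\xi_0$ with $D_{v_0}P_k(\xi_0)=1$. Then $|b|\gg1$. After dividing by $b$ we may assume that $w=(v,1)$, that $v$ is as close as we please to $v_0$, and that $D_w^lp=O(\rho^{2n+1})$ at $a$ and $a'$ for $0\le l\le3n$. By (T3), both maps
\begin{equation}\label{twomaps}
v\mapsto(D_v^lP_k(\xi))_{1\le l\le n},\qquad\xi\mapsto(D_v^lP_k(\xi))_{0\le l\le n-1}
\end{equation}
have invertible derivative at $(\xi_0,v_0)$. They are therefore uniformly bi-Lipschitz near that point. Near $\xi_0$ there is also a smooth function $\mathbf v(\xi)$, with $\mathbf v(\xi_0)=v_0$, that the first map sends to $(1,0,\ldots,0)$. We take $U$ well inside these neighborhoods and define
\[
\Lambda(\xi,\tau)=\xi-(\tau-\tau_*)\mathbf v(\xi).
\]
For fixed $\tau\in I$ this is bi-Lipschitz in $\xi$, because $\rho$ is small.

Let $\ell(\tau)=(\xi_*+(\tau-\tau_*)v,\tau)$ be the line through $a$ in the direction $w$. Taylor expansion at $a$ gives
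\begin{equation}\label{alongline}
|D_w^lp(\ell(\tau))|\ll\rho^{2n+1}+\rho^{3n+1-l}\ll\rho^{2n+1}\qquad(\tau\in I,\ 0\le l\le n).
\end{equation}
The case $l=0$ is (i). By \eqref{alongline} and the first map in \eqref{twomaps}, $\mathbf v=v+O(\rho^{2n+1})$ along this part of $\ell$. Hence $\Lambda(\ell(\tau))=\Lambda(a)+O(\rho^{2n+1})$ for $\tau\in I$, and (ii) follows from the bi-Lipschitz property of $\Lambda$.

If $\tau'$ is the last coordinate of $a'$, then \eqref{alongline} and the second map in \eqref{twomaps} give $|a'-\ell(\tau')|\ll\rho^{2n+1}$. This proves \eqref{samelabel}. Finally, (iii) and (iv) hold by continuity, since $(\xi_*,v)$ is close to $(\xi_0,v_0)$ and the latter has contact order at most $j$. \qed

\section{A multilinear estimate under finite-order transversality}\label{sec:multi}

In this section $d\ge2$ and $J\ge1$ are arbitrary, and implied constants depend only on $d,J$ and a parameter $A$. A measure $\nu$ on $\R^d$ is \emph{admissible} if $\nu(B(X,r))\le Ar^{d-1}$ for all $X$ and all $r\ge1$. For such a measure,
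\begin{equation}\label{triv2}
\int|F|^2\,d\nu\ll\|F\|_2^2\qquad\text{if $F$ has spectrum in }B(0,A).
\end{equation}
Indeed, $|F|^2\ll|F|^2*|\phi|$ for a suitable Schwartz function $\phi$, and $|\phi|*\nu\ll1$.

Sets $Z_1,\ldots,Z_N\subset\R^d$ are \emph{$\kappa$-transverse} for a polynomial $q$ if, for every unit vector $w$ and every choice of points $a_i\in Z_i$,
\[
\max_{1\le i\le N}\ \max_{1\le l\le J}|D_w^lq(a_i)|\ge\kappa.
\]
For $J=1$ this says that the normals span $\R^d$. For larger $J$ it allows a common tangent direction, provided the contact is of order at most $J$ at one of the points.

\begin{prop}\label{prop:multi}
Put $c=(24d^4)^{-(dJ+1)}$. Let $q$ be a real polynomial whose degree and coefficients are bounded by $A$. Let $0<\del,\kappa\le1$ and $N\le A$, and suppose that $Z_1,\ldots,Z_N\subset B(0,A)\cap\{|q|\le\del\}$ are $\kappa$-transverse for $q$. If $\nu$ is admissible and $F_i$ has spectrum in $Z_i$, then
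\[
\Ical(\mathbf F)\ll\kappa^{-1}\del^c\,\Ecal(\mathbf F).
\]
\end{prop}

We prove this by iterating the next lemma. It either gains a power of $\del$, or forces the spectra to satisfy twice as many equations, with less precision.

\begin{lemma}\label{lem:step}
Let $\Qcal$ be a set of at most $A$ real polynomials with degrees and coefficients bounded by $A$. Let $F_1,\ldots,F_N$, with $N\le A$, have spectra in sets $Y_i\subset B(0,A)$ on which $|q|\le A\del$ for every $q\in\Qcal$. Let $\nu$ be admissible, let $\del$ be sufficiently small, and put $\del'=\del^{1/(24d^4)}$. Then there is a countable family of unit vectors $w_Q$ and tuples $\mathbf G_Q=(G_{i,Q})_{i\le N}$ such that
\[
\Ical(\mathbf F)\ll\del'\Ecal(\mathbf F)+\sum_Q\Ical(\mathbf G_Q),\qquad\sum_Q\Ecal(\mathbf G_Q)\ll\Ecal(\mathbf F).
\]
Moreover $G_{i,Q}$ has spectrum in a set within $O(\del')$ of $Y_i$, on which $|q|+|D_{w_Q}q|\ll\del'$ for every $q\in\Qcal$.
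\end{lemma}

The directions produced at different stages need not agree. A lemma from linear algebra lets us replace them by a single one.

\begin{lemma}\label{lem:basis}
Among any $dJ+1$ unit vectors $w_i\in\R^d$ there is one, $w$, such that for each $1\le l\le J$ the operator $D_w^l$ is a linear combination of products $D_{w_{i_1}}\cdots D_{w_{i_l}}$ with distinct indices. The absolute values of the coefficients sum to at most $d^l$.
\end{lemma}

Our one deep input is the theorem of Bennett, Carbery and Tao \cite[Theorem 1.16 and Lemma 2.2]{BCT06}. Let $S_1,\ldots,S_d\subset B(0,A)$ be graphs with bounded $C^2$ norm, such that the normals to $S_l$ lie within $1/(10d)$ of the $l$th coordinate vector. If $R\ge1$ and $H_l$ has spectrum in the $O(1/R)$-neighborhood of $S_l$, then for every ball $B_R$ of radius $R$ and every $\eta>0$,
\begin{equation}\label{BCT}
\Big\|\prod_{l=1}^d|H_l|^{1/d}\Big\|_{L^{2d/(d-1)}(B_R)}^2\ll_\eta R^{\eta-1}\prod_{l=1}^d\|H_l\|_2^{2/d}.
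\end{equation}

\subsection{Proof of Lemma \ref{lem:basis}}
Given a finite set of vectors, choose from it a basis of its span whose parallelepiped has maximal volume (an Auerbach basis). By Cramer's rule, every vector in the set is a combination of this basis with coefficients in $[-1,1]$. Remove the basis and repeat, $J$ times in all. At most $dJ$ vectors are removed, so some $w$ remains. Expand the $m$th factor of $D_w^l$ in the $m$th basis. \qed

\subsection{Proof of Lemma \ref{lem:step}}
Set $L=\del^{-1/(6d^3)}$, so that $\del'=L^{-1/(4d)}$. Tile frequency space by cubes $\theta$ of side $1/L$ with centers $c_\theta$, and write $F_i=\sum_\theta F_{i,\theta}$; there are $O(L^d)$ terms. Tile physical space by cubes $Q$ of side $L$ with centers $X_Q$. Define
\[
m_{i,\theta}(Q)=\sup_X|F_{i,\theta}(X)|\Big(1+\frac{|X-X_Q|}L\Big)^{-d^2},\qquad M(Q)^2=\sum_{i,\theta}m_{i,\theta}(Q)^2.
\]
With $\varpi(Y)=L^{-d}(1+|Y|/L)^{-2d}$ we have the standard local constancy estimate
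\begin{equation}\label{peetre}
m_{i,\theta}(Q)^{2/d}\ll\int|F_{i,\theta}(X+Y)|^{2/d}\varpi(Y)\,dY\qquad(X\in Q).
\end{equation}
To see it, reproduce $F_{i,\theta}$ by convolution with a modulated Schwartz function at scale $L$. This gives $m_{i,\theta}(Q)\ll L^{-d}\int|F_{i,\theta}(X+Y)|(1+|Y|/L)^{-d^2}dY$, and we bound a power $1-2/d$ of the integrand by the supremum. From \eqref{peetre}, H\"older's inequality and Plancherel's theorem,
\begin{equation}\label{Msum}
\sum_QL^dM(Q)^2\ll\Ecal(\mathbf F).
\end{equation}

We may ignore cubes with $M(Q)=0$. Call $(i,\theta)$ \emph{significant} for $Q$ if $m_{i,\theta}(Q)\ge L^{-d}M(Q)$. Call $Q$ \emph{broad} if there are significant pairs $(i_l,\theta_l)$ and polynomials $q_l\in\Qcal$, for $1\le l\le d$, such that the matrix $G$ with rows $\nabla q_l(c_{\theta_l})$ has $|\det G|\ge L^{-1/4}$. Repetitions are allowed. Otherwise call $Q$ \emph{narrow}.

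\subsubsection*{Narrow cubes}
Consider the vectors $\nabla q(c_\theta)$, with $q\in\Qcal$ and $(i,\theta)$ significant for some $i$. Choose $d$ of them successively, each as far as possible from the span of its predecessors. These distances decrease and their product is less than $L^{-1/4}$. Hence all the vectors lie within $\del'$ of a hyperplane; let $w_Q$ be its unit normal.

Fix a Schwartz function $\psi$ with spectrum in $B(0,1)$ and $|\psi|\ge1$ on $[-1,1]^d$, and put
\[
G_{i,Q}(X)=\psi\Big(\frac{X-X_Q}L\Big)\sum_{\theta:\,(i,\theta)\text{ significant}}F_{i,\theta}(X).
\]
The claims about the spectrum hold, because it has been enlarged by only $O(1/L)$. The summands have spectra with bounded overlap, so $\Ecal(\mathbf G_Q)\ll L^dM(Q)^2$. The omitted terms sum to $O(M(Q))$ on $Q$, and $\nu(Q)\ll L^{d-1}$. Therefore
\[
\int_Q\min_i|F_i|^2\,d\nu\ll\Ical(\mathbf G_Q)+L^{d-1}M(Q)^2.
\]
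By \eqref{Msum}, the narrow cubes contribute as claimed.

\subsubsection*{Broad cubes}
On a broad cube,
\[
\min_i|F_i|^2\ll L^dM(Q)^2\le L^{3d}\prod_lm_{i_l,\theta_l}(Q)^{2/d}.
\]
There are $O(L^{d^2})$ choices of $(i_l,\theta_l,q_l)_{l\le d}$. Fix one, and set $W=\sum_Q\nu(Q)L^{-d}\mathbf 1_Q$. We claim that if $H_l$ is any translate of $F_{i_l,\theta_l}$, then
\begin{equation}\label{broad}
\int W\prod_l|H_l|^{2/d}\ll L\del^{1/(2d)}\prod_l\|H_l\|_2^{2/d}.
\end{equation}
Granting this, \eqref{peetre} and Fubini's theorem bound the total contribution of the broad cubes by
\[
L^{d^2+3d+1}\del^{1/(2d)}\Ecal(\mathbf F)=L^{-2d^2+3d+1}\Ecal(\mathbf F)\le L^{-1}\Ecal(\mathbf F),
\]
which finishes the proof.

To prove \eqref{broad}, note that $\|G\|\ll1$ and $\|G^{-1}\|\ll L^{1/4}$. Write the frequency variable of $H_l$ as $c_{\theta_l}+\sigma G^{-1}u$, where $\sigma$ is a large enough constant multiple of $1/L$ that $\theta_l$ corresponds to a subset of $|u|\le1$. In the variable $u$, the polynomial $\sigma^{-1}q_l$ equals a constant, plus $u_l$, plus a term of $C^2$ norm $O(\sigma\|G^{-1}\|^2)=O(L^{-1/2})$ on bounded sets. So \eqref{BCT} applies with $R=(L\del)^{-1}$.

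In the original variables, $B_R$ becomes an ellipsoid $E$ of diameter $O(1/\del)$. The Jacobian $\sigma^{-d}|\det G|$ is $\gg1$ and enters the right side of \eqref{BCT} to the power $-1/d$, so we may drop it. Since $W\ll1$ and $\nu$ is admissible, $\|W\|_{L^d(E)}\ll\del^{-(d-1)/d}$. H\"older's inequality and \eqref{BCT} with $\eta=1/(2d)$ now give \eqref{broad} with the integral restricted to $E$.

Finally, cover $\R^d$ by a lattice of translates of $E$. On each translate, first multiply the $H_l$ by a Schwartz function adapted to it whose spectrum lies in $|u|\le1/R$. Summing with H\"older's inequality proves \eqref{broad}. \qed

\subsection{Proof of Proposition \ref{prop:multi}}
By \eqref{triv2} we may assume that $\del^c/\kappa$ is smaller than any given constant. Apply Lemma \ref{lem:step} with $\Qcal=\{q\}$. Apply it again to each resulting tuple, with $\Qcal=\{q,D_{w_Q}q\}$ and $\del'$ in place of $\del$, increasing $A$ as needed. Continue for $dJ+1$ stages in all. The error terms total $O(\del^c\Ecal(\mathbf F))$.

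Each tuple $\mathbf G$ at the last stage comes with unit vectors $w_1,\ldots,w_{dJ+1}$. The function $G_i$ has spectrum in a set within $O(\del^c)$ of $Z_i$, on which $D_{w_{i_1}}\cdots D_{w_{i_l}}q=O(\del^c)$ for all distinct indices $i_1,\ldots,i_l$. If every $G_i$ were nonzero, Lemma \ref{lem:basis} would give a unit vector $w$ and points $a_i\in Z_i$ with $D_w^lq(a_i)=O(\del^c)$ for all $i$ and all $1\le l\le J$. This contradicts $\kappa$-transversality. So some $G_i$ vanishes, and $\Ical(\mathbf G)=0$. \qed

\section{Reducing the maximal operator to a neighborhood of one line}\label{sec:reduce}

We now begin the proof of Theorem \ref{thm:est}. Take $d=n+1$ and $J=3n$ in Proposition \ref{prop:multi}, so that $j_0=9n^2/c$. Thus
\begin{equation}\label{gamma}
\ga\le c/(9n^2),\qquad\ga\le1/j.
\end{equation}
By compactness, we may assume that the spectrum of $F$ lies over one of the balls $U$ in Proposition \ref{prop:link}. By \eqref{trivial}, we may assume that $\del$ is small.

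Let $t(x)$ be a measurable function, and let $\nu$ be the image of Lebesgue measure under $x\mapsto(x,t(x))$. The $\nu$-measure of a set is at most the measure of its projection to $\R^n$. In particular $\nu$ is admissible. Put
\[
K=\lceil\del^{-\ep}\rceil,\qquad B=k(n+2)+3.
\]
Since $\ep$ is arbitrary, it suffices to prove $\int|F|^2d\nu\ll K^C\del^\ga\|F\|_2^2$ uniformly in $t(\cdot)$. We will deduce this from the following estimate.

\begin{prop}\label{prop:sep}
Let $I$ be an interval of length $\rho\in[\del^\ga,K^{-B}]$, and let $I_0,\ldots,I_k\subset I$ be intervals at mutual distance at least $\rho/K$. If $F_i$ has spectrum in $\{\xi\in U,\ \tau\in I_i,\ |p|\le\del\}$, then
\begin{equation}\label{goal}
\Ical(\mathbf F)\ll K^C\del^\ga\,\Ecal(\mathbf F).
\end{equation}
\end{prop}

\subsection{Separating the time frequencies}
Let $F_I$ denote the part of $F$ with $\tau\in I$. At the cost of a factor $O(K^B)$, it is enough to treat $F_I$ with $|I|=K^{-B}$.

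Given any $I$, divide it into $K$ equal intervals $I'$, and at a given point let $M=\max|F_{I'}|$. If at most $2k$ of the intervals have $|F_{I'}|\ge M/K$, then $|F_I|\le(2k+1)M$. Otherwise we can choose $k+1$ of them, no two adjacent, and $|F_I|\le K^2\min_i|F_{I_i}|$. For $\del^\ga\le|I|\le K^{-B}$, Proposition \ref{prop:sep} therefore gives
\[
\int|F_I|^2d\nu\ll\sum_{I'}\int|F_{I'}|^2d\nu+K^C\del^\ga\|F_I\|_2^2.
\]
After $O(1/\ep)$ iterations the intervals are shorter than $\del^\ga$, and \eqref{trivial} applies. The pieces at each stage are orthogonal, so Theorem \ref{thm:est} follows. It remains to prove Proposition \ref{prop:sep}.

\subsection{A selection lemma}
Consider $N$ cubes $\om$ from a fixed grid, and write $\om^*$ for the concentric dilate of $\om$ by a factor $5$. Call a tuple of cubes \emph{spread} if two of its members have disjoint closures.

\begin{lemma}\label{lem:select}
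Suppose that $F_i=\sum_\om F_{i,\om}$ for $0\le i\le k$, and put $F_{i,\om^*}=\sum_{\om'\subset\om^*}F_{i,\om'}$. Then pointwise
\[
\min_i|F_i|\le2\max_\om\min_i|F_{i,\om^*}|+2N\max_{(\om_i)\ \mathrm{spread}}\min_i|F_{i,\om_i}|.
\]
\end{lemma}

\begin{proof}
Let $m=\min_i|F_i|>0$, and call $\om$ \emph{large for $i$} if $|F_{i,\om}|\ge m/(2N)$. For each $i$ the other cubes contribute less than $m/2$, so a large cube exists. If some tuple of large cubes is spread, the second term is at least $m$.

Otherwise fix cubes $\om_0,\om_1$ that are large for $0,1$ respectively. Every cube that is large for some $i\ne0$ touches $\om_0$, and every cube that is large for $0$ touches $\om_1$. So all large cubes lie in $\om_0^*$, and $|F_{i,\om_0^*}|\ge m/2$ for every $i$.
\end{proof}

In our applications, $F_{i,\om}$ is the part of $F_i$ on which some function of the frequency takes values in $\om$. Writing $\mathbf F_{\om^*}=(F_{i,\om^*})_i$, we then have
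\begin{equation}\label{overlap}
\sum_\om\Ecal(\mathbf F_{\om^*})\le5^n\Ecal(\mathbf F).
\end{equation}

\subsection{Localizing to a line}
In Proposition \ref{prop:sep} we have $\del\le\rho^{2n+1}$ and $\rho/K\ge\rho^2$. Thus the spectra lie in the set $Z$ of Proposition \ref{prop:link}. Moreover, two subsets of $Z$ lying over different intervals $I_i$ are $\rho^{2n+1}$-transverse for $p$ unless they contain a linked pair of points.

Decompose each $F_i$ according to the cube $\om$ of side $\rho^{2n}$ that contains $\Lambda(\xi,\tau)$. There are $N\ll\rho^{-2n^2}$ cubes. Apply Lemma \ref{lem:select}.

For a spread tuple, keep only two functions whose cubes do not touch. By \eqref{samelabel}, their spectra contain no linked pair. There are $O(N^2)$ such pairs of functions. By Proposition \ref{prop:multi} and \eqref{gamma}, the spread term contributes to $\Ical(\mathbf F)$ at most a constant times
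\[
N^4\rho^{-(2n+1)}\del^c\,\Ecal(\mathbf F)\ll\rho^{-(9n^2-1)}\del^c\,\Ecal(\mathbf F)\le\del^\ga\Ecal(\mathbf F).
\]
By \eqref{overlap}, it remains to prove \eqref{goal} for each tuple $\mathbf F_{\om^*}$. If the spectra of its first two members contain no linked pair, then Proposition \ref{prop:multi} again suffices. Otherwise Proposition \ref{prop:link} supplies $\xi_*$ and $v$, and by part (ii) every spectrum in the tuple satisfies
\begin{equation}\label{tube}
|\xi-\xi_*-(\tau-\tau_*)v|\ll\rho^{2n}.
\end{equation}

\section{The contribution of a line}\label{sec:line}

This section completes the proof of Proposition \ref{prop:sep}, and hence of Theorem \ref{thm:est}.

\begin{prop}\label{prop:line}
In the setting of Proposition \ref{prop:sep}, suppose that the spectra also satisfy \eqref{tube}, where $\xi_*,v$ are as in Proposition \ref{prop:link}. Then \eqref{goal} holds.
\end{prop}

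\subsection{Boxes}
Let $b_0,\ldots,b_{n-1}$ be the basis dual to $\nabla D_v^lP_k(\xi_*)$, $0\le l<n$. By Proposition \ref{prop:link}(iii), $|b_i|\ll1$. For $y\in\R$ and $z=(z_0,\ldots,z_{n-1})$, measured in the maximum norm, set
\[
\Phi(y,z)=\Big(\xi_*+\rho yv+\sum_ii!\,\rho^{-i}z_ib_i,\ \tau_*+\rho y\Big),\qquad\tilde p=p\circ\Phi.
\]
If $|y|\le1$ and $|z|\ll\rho^{2n}$, then the sum over $i$ is $O(\rho^{n+1})$. Expanding $\nabla P_k$ along the line, we find in this range that
\begin{equation}\label{grad}
\partial_{z_i}\tilde p(y,z)=-y^i+O(\rho^{n-i})=-y^i+O(\rho).
\end{equation}

A \emph{box} consists of an affine map $\lam:\R\to\R^n$ and a \emph{width} $\mu>0$ such that
\[
|\tilde p(y,\lam(y))|\le\mu\qquad(|y|\le1).
\]
We identify it with the image of $[-1,1]^d$ under the affine map $\Psi(y,z)=\Phi(y,\lam(y)+\mu z)$. By \eqref{tube} and Proposition \ref{prop:link}(i), the spectra lie in a box with $\lam=0$ whose width $\mu_0$ is a constant multiple of $\rho^{2n}$. All the boxes that we use will have $\mu\le\mu_0$ and $|\lam(y)|\ll\mu_0$ for $|y|\le1$.

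The axis of such a box is a line with base point $\xi_*+O(\rho^{n+1})$ and direction $(v+O(\rho^n),1)$. By Proposition \ref{prop:link}(iv), some coefficient of the polynomial $\tilde p(y,\lam(y))$ is $\gg\rho^j$ in absolute value. Hence every box satisfies
\begin{equation}\label{width}
\mu\gg\rho^j.
\end{equation}

Fix a box, and put $q=\mu^{-1}p\circ\Psi$ and $h(y)=q(y,0)$. Then $|h|\le1$ on $[-1,1]$, so $h$ has bounded coefficients. By \eqref{grad}, the polynomial $q$ differs by $O(\rho)$ on $[-1,1]^d$ from
\[
q_0(y,z)=h(y)-\sum_{i=0}^{n-1}z_iy^i.
\]
Both have degree at most $k$, so all coefficients of $q-q_0$ are $O(\rho)=O(K^{-B})$.

\begin{lemma}\label{lem:rescale}
Suppose that $\mu\ge\del$, and that $Z_0,\ldots,Z_k\subset[-1,1]^d\cap\{|q|\le\del/\mu\}$ are $K^{-B}$-transverse for $q$. If $F_i$ has spectrum in $\Psi(Z_i)$, then \eqref{goal} holds.
\end{lemma}

\begin{proof}
Let $T$ be the linear part of $\Psi$. Then $|F_i(X)|=|\tilde F_i(T^\top X)|$, where $\tilde F_i$ has spectrum in $Z_i$ and $\|\tilde F_i\|_2^2=|\det T|\,\|F_i\|_2^2$. The last row of $T$ is $(\rho,0,\ldots,0)$. So the preimage under $T^\top$ of a ball of radius $r$ is an ellipsoid of volume $O(r^d/|\det T|)$, whose central chord in the $t$-direction has length $2r/\rho$. Its projection to $\R^n$ has measure $O(\rho r^{d-1}/|\det T|)$.

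Thus the image of $\rho^{-1}|\det T|\,\nu$ under $T^\top$ is admissible. Proposition \ref{prop:multi} gives
\[
\Ical(\mathbf F)\ll K^B\rho(\del/\mu)^c\,\Ecal(\mathbf F).
\]
By \eqref{gamma} and \eqref{width}, $\rho(\del/\mu)^c\le\rho(\del/\mu)^\ga\ll\rho^{1-j\ga}\del^\ga\le\del^\ga$.
\end{proof}

\subsection{Common tangent directions inside a box}
Write $h=\sum_lh_ly^l=h_{\rm lo}+h_{\rm hi}$, where $h_{\rm lo}$ consists of the terms of degree at most $n$. For $\beta=(\beta_1,\ldots,\beta_{n-1})$, put $\beta_0=h_0$ and $\beta_n=0$, and define a line by
\[
\lam^\beta_i(y)=\beta_i+(h_{i+1}-\beta_{i+1})y\qquad(0\le i\le n-1).
\]
Then $\sum_i\lam_i^\beta(y)y^i=h_{\rm lo}(y)$, so that
\begin{equation}\label{onaxis}
q_0(y,\lam^\beta(y))=h_{\rm hi}(y).
\end{equation}
Given $(y,z)$, the equations $z_i=\lam_i^\beta(y)$ for $1\le i\le n-1$ form a triangular system in $\beta$, with ones on the diagonal. Call its solution $\beta(y,z)$. For $|y|\le1$ this is an affine function of $z$ with bounded coefficients. By \eqref{onaxis}, the remaining coordinate satisfies
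\begin{equation}\label{zzero}
z_0-\lam_0^{\beta(y,z)}(y)=h_{\rm hi}(y)-q_0(y,z).
\end{equation}

\begin{lemma}\label{lem:model}
Let $a_m=(y_m,z^m)\in[-1,1]^d$ for $0\le m\le k$, with the $y_m$ at mutual distance at least $1/K$. Suppose that a unit vector $w$ satisfies $|D_w^lq(a_m)|\le K^{-B}$ for all $m$ and all $1\le l\le n+1$. Then the coefficients of $h_{\rm hi}$ are $O(K^{-3})$, and $|\beta(a_m)-\beta(a_0)|\ll K^{-3}$ for all $m$.
\end{lemma}

\begin{proof}
By Lagrange interpolation, a polynomial of degree at most $k$ that is $O(\eta)$ at each $y_m$ has coefficients $O(K^k\eta)$.

The hypothesis also holds for $q_0$, up to a constant factor. Write $w=(w',u)$ with $u=(u_0,\ldots,u_{n-1})$. The case $l=1$ gives $|\sum_iu_iy_m^i|\ll|w'|+K^{-B}$ for each $m$. Hence $|u|\ll K^k(|w'|+K^{-B})$, and so $|w'|\gg K^{-k}$. Divide $w$ by $w'$, so that now $w=(1,u)$. Put $r^m=z^m-y_mu$ and
\[
g_m(y)=q_0(y,r^m+yu)=h(y)-\sum_i(r_i^m+u_iy)y^i.
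\]
Then $g_m^{(l)}(y_m)=O(K^{k(n+1)-B})$ for $1\le l\le n+1$. Since $g_m^{(n+1)}=h^{(n+1)}$ for every $m$, interpolation shows that the coefficients of $h_{\rm hi}$ are $O(K^{k(n+2)-B})=O(K^{-3})$.

Next, $g_m-h_{\rm hi}$ has degree at most $n$, and its derivatives of orders $1,\ldots,n$ at $y_m$ are $O(K^{-3})$. Its nonconstant coefficients are therefore $O(K^{-3})$. That is,
\[
r_i^m=h_i-u_{i-1}+O(K^{-3})\quad(1\le i\le n-1),\qquad u_{n-1}=h_n+O(K^{-3}).
\]
Set $\beta_i=h_i-u_{i-1}$ for $1\le i\le n-1$; this does not depend on $m$. Then $z_i^m=\lam_i^\beta(y_m)+O(K^{-3})$ for $1\le i\le n-1$, and so $\beta(a_m)=\beta+O(K^{-3})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:line}}
Suppose that the spectra lie in a box $(\lam,\mu)$. If $\mu<K^2\del$, then \eqref{width} gives $\rho\ll(K^2\del)^{1/j}\le K\del^\ga$, and \eqref{goal} follows from \eqref{trivial}.

So assume $\mu\ge K^2\del$. In the coordinates $(y,z)$, the spectra satisfy $|q|\le\del/\mu\le K^{-2}$, and their $y$-ranges are at mutual distance at least $1/K$. If some coefficient of $h_{\rm hi}$ exceeds $K^{-2}$ in absolute value, they are $K^{-B}$-transverse by Lemma \ref{lem:model}. In that case Lemma \ref{lem:rescale} gives \eqref{goal}.

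Otherwise, decompose each $F_i$ according to the cube $\om$ of side $K^{-2}$ that contains $\beta(y,z)$. There are $O(K^{2n})$ cubes. By Lemma \ref{lem:model}, the spectra in each spread tuple are $K^{-B}$-transverse. There are $O(K^C)$ such tuples, so Lemmas \ref{lem:select} and \ref{lem:rescale} yield
\begin{equation}\label{recursion}
\Ical(\mathbf F)\ll K^C\del^\ga\Ecal(\mathbf F)+\sum_\om\Ical(\mathbf F_{\om^*}).
\end{equation}

Let $\beta$ be the center of $\om$. By \eqref{zzero}, the spectra of $\mathbf F_{\om^*}$ satisfy $|z-\lam^\beta(y)|\ll K^{-2}$. By \eqref{onaxis}, $|q(y,\lam^\beta(y))|\ll K^{-2}$ for $|y|\le1$. As $K$ is large, $(\lam+\mu\lam^\beta,\mu/K)$ is a box, and it contains these spectra.

We may therefore apply the same argument to each $\mathbf F_{\om^*}$, starting from the box $(0,\mu_0)$. Each step moves the axis by at most $\mu$ times a constant depending only on $n$ and $k$. The bound $|\lam|\ll\mu_0$ is thus maintained. The width falls below $K^2\del$ after $O(1/\ep)$ steps, and by \eqref{overlap} and \eqref{recursion} each step costs only a constant factor. This proves \eqref{goal}. \qed

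\section{Conclusion of the proof}\label{sec:end}

\subsection{The upper bound in Theorem \ref{thm:main}}
Data with Fourier support in a fixed ball satisfy \eqref{max} by the Cauchy--Schwarz inequality. By a dyadic decomposition, it suffices to show for large $R$ that
\begin{equation}\label{dyadic}
\Big\|\sup_{t}|T_t^Pf|\Big\|_{L^2(B(0,1))}^2\ll R^{1-\ga+\ep}\|f\|_2^2
\end{equation}
when $\hat f$ is supported in $3R/4\le|\xi|\le3R/2$. Write $f(x)=g(Rx)$ and $P_R(\xi)=R^{-k}P(R\xi)$. Then $T_t^Pf(x)=u(Rx,R^kt)$, where $u(\cdot,t)=T_t^{P_R}g$.

Choose a Schwartz function $\psi$ on $\R^n$ with Fourier support in $B(0,1)$ and $|\psi|\ge1$ on $B(0,1)$. Set $F(x,t)=\psi(x/R)u(x,t)$. Since $P_R=P_k+O(1/R)$ on bounded sets, the Fourier transform of $F$ is supported in $\{1/2\le|\xi|\le2,\ |p|\ll1/R\}$.

We also have the local smoothing bound $\|F\|_{L^2(\R^d)}^2\ll R\|g\|_2^2$ (compare \cite{KPV91}). Indeed, by (T1) we can split $\hat g$ into boundedly many pieces, each supported in a ball on which $|\partial_iP_R|\gg1$ for some $i$. For such a piece, change variables from $\xi_i$ to $P_R(\xi)$ and apply Plancherel's theorem. This bounds the integral of $|u|^2$ over each hyperplane $x_i=\text{constant}$ by $O(\|g\|_2^2)$, and we integrate in $x_i$ against the cutoff.

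Theorem \ref{thm:est}, with $\del$ comparable to $1/R$, now gives $\int_{|x|\le R}\sup_t|u|^2\ll R^{1-\ga+\ep}\|g\|_2^2$. This is \eqref{dyadic} after rescaling. \qed

\subsection{Proof of Proposition \ref{prop:lower}}
We follow \cite{RVV06,Chu26}. Let $(\xi_0,v)$ be non-horizontal, with contact order at least $j$, where $2\le j<\infty$. After a rotation we may take $v=e_1$. Put $b=\partial_1P_k(\xi_0)\ne0$ and $S=R^{1-1/j}$. For a small constant $c_0$, let $\hat f$ be the indicator function of
\[
\{R\xi_0+(y,\eta):|y|\le c_0S,\ \eta\in\R^{n-1},\ |\eta|\le c_0\}.
\]
Since $R^{k-j}S^j=R^{k-1}$, on this set
\[
P(R\xi_0+(y,\eta))=P(R\xi_0)+bR^{k-1}y+O(c_0R^{k-1}).
\]
For $x\in B(0,1)$ with $bx_1<0$, choose $t=-x_1/(bR^{k-1})$, which lies in $(0,1)$ for large $R$. The phase in $T_t^Pf(x)$ then varies by only $O(c_0)$, so $|T_t^Pf(x)|\gg S$. On the other hand $\|f\|_{H^s}\ll R^sS^{1/2}$. Letting $R\to\infty$ in \eqref{max} gives $s\ge\frac12-\frac1{2j}$. If $j(P)=\infty$, we let $j\to\infty$. This also completes the proof of Theorem \ref{thm:main}. \qed

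\section{Forms and contact order: genericity and remarks}\label{sec:generic}

Theorem \ref{thm:strata} and Theorem \ref{thm:generic}(i) follow from Theorem \ref{thm:main} and the next lemma.

\begin{lemma}\label{lem:generic}
\begin{enumerate}[(a)]
\item A generic form of degree $k\ge2n$ is tame and has $j(P)\le2n$.
\item If $j>2n$ and $k\ge j+2n$, then a generic form in $\Lcal_{j,k}$ is tame and has $j(P)=j$.
\end{enumerate}
\end{lemma}

Parts (ii) and (iii) of Theorem \ref{thm:generic} follow from Proposition \ref{prop:lower}, the known bound $s_c(P)\le1/2$ under (T1), and the following result.

\begin{prop}\label{prop:odd}
A generic form of odd degree $k\ge3$ has $j(P)\ge2n-1$. If also $k\le2n-3$, then $j(P)=\infty$.
\end{prop}

\subsection{Proof of Lemma \ref{lem:generic}}
We count dimensions. Suppose that each point of a semialgebraic set of dimension less than $m$ imposes $m$ independent linear conditions on a linear space of forms, and that these conditions vary semialgebraically. Then a generic form satisfies them at no point of the set.

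Pairs of linearly independent unit vectors $(\xi,v)$ form a set of dimension $2n-2$. For such a pair, restriction to the line $\xi+uv$ maps the forms of degree $m$ onto the polynomials in $u$ of degree at most $m$.

(a) A failure of (T2) at $(\xi,v)$ imposes $2n-1$ independent conditions, and so does the requirement that $v$ be special at $\xi$. A failure of (T1) imposes $n$ independent conditions at a point of the sphere. So a generic form satisfies (T1) and (T2) and has no special pairs. A non-horizontal pair with $v\in\R\xi$ has contact order $2$. Hence $j(P)\le2n$.

(b) If $\xi\notin\R e_1$, then $\xi_i\ne0$ for some $i\ge2$. The space $\Lcal_{j,k}$ contains all products of $X_i^j$ with forms of degree $k-j\ge2n$. These realize every gradient at $\xi$, and every Taylor polynomial of order $2n$ along $\xi+uv$. So the counts in (a) apply at all such $\xi$.

By homogeneity it remains to consider $\xi=e_1$. Generically the coefficients $a,b,b'$ of $X_1^k$, $X_1^{k-1}X_2$, $X_1^{k-j}X_2^j$ are nonzero. Then (T1) and (T2) hold at $e_1$, and $(e_1,e_2)$ is non-horizontal with contact order exactly $j$. The determinant in (T3) for this pair is a polynomial on $\Lcal_{j,k}$. It is not identically zero, as one sees from the form
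\[
X_1^{k-1}X_2+\sum_{l=2}^{n-1}X_1^{k-l-1}X_2^lX_{l+1}.
\]

Finally we rule out other special directions at $e_1$. If $v_i\ne0$ for some $i\ge3$, use the multiples of $X_i$, all of which lie in $\Lcal_{j,k}$. They show that being special imposes $2n-1$ independent conditions, while $v$ ranges over a set of dimension $n-1$. If $v=e_2+\sigma e_1$ with $\sigma\ne0$, then for $2\le l<j$ the coefficient of $u^l$ in $P_k(e_1+uv)$ is $\binom kl\sigma^{l-1}(a\sigma+lb/k)$. Since $b\neq0$, this cannot vanish for both $l=2$ and $l=3$. \qed

\subsection{Proof of Proposition \ref{prop:odd}}
Let $V$ be the manifold of orthonormal pairs $(\xi,v)$ in $\R^n$. We use the following Borsuk--Ulam theorem \cite{FH88,CCFH19}. Let $g_1:V\to\R^{n-1}$ be continuous, odd in $\xi$ and even in $v$, and let $g_2:V\to\R^{n-2}$ be continuous, even in $\xi$ and odd in $v$. Then $g_1$ and $g_2$ have a common zero.

Since $k$ is odd, we may take the components of $g_1$ to be $D_v^lP_k(\xi)$ for $l=2,4,\ldots,2n-2$, and those of $g_2$ to be $D_v^lP_k(\xi)$ for $l=3,5,\ldots,2n-3$. Thus, with $m=\min\{k,2n-2\}$, the set
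\[
Y=\{(\xi,v)\in V:D_v^lP_k(\xi)=0\text{ for }2\le l\le m\}
\]
is nonempty.

For each $(\xi,v)\in V$, the linear map $P_k\mapsto(D_v^lP_k(\xi))_{1\le l\le m}$ is onto. By parametric transversality, for almost every $P_k$ the set $Y$ is a manifold, and its horizontal pairs form a submanifold of codimension one, possibly empty. The exceptional set of forms is semialgebraic, so this holds generically. Hence $Y$ contains a non-horizontal pair. Its contact order is at least $2n-1$, and is infinite if $m=k$. \qed

\subsection{Codimension of the class of forms}
The space $\Lcal_{j,k}$ has codimension $j-2$. By the proof of Lemma \ref{lem:generic}, its generic member has a single special pair up to scaling. Such pairs move in a family of dimension $2n-2$ under $\mathrm{GL}_n(\R)$, so the union of the orbits has codimension $j-2n$. Tameness and $j(P)$ are invariant under this action, so Theorem \ref{thm:strata} extends to these orbits.

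Finally, $\Lcal_{j,k}$ contains $X_1^k+\cdots+X_n^k$, so its generic member is Dwork-regular. Its generic member also has intertwining rank $n$, and its rational points are dense. Theorem \ref{thm:strata} therefore gives the exact threshold for rational Dwork-regular forms for which \cite{CP23} gives only $s_c\ge1/4$.

\end{document}
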